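# The monodromy property holds for every K3 surface

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $k$ be algebraically closed of characteristic $0$, and put $R=k[[t]]$ and $K=k((t))$. Let $\mathcal M=K_0^{\hat\mu}(\mathrm{Var}_k)[\mathbb L^{-1}]$. Let $X$ be a K3 surface over $K$ with a volume form $\omega$.

Choose an snc model $\mathcal X$ with special fibre $\sum_{i\in I}N_iE_i$. Let $\nu_i$ be the order of $\omega$ along $E_i$ as a section of $\omega_{\mathcal X/R}(\mathcal X_{k,\rm red}-\mathcal X_k)$. The motivic zeta function is
$$
Z_{X,\omega}(T)=\sum_{\emptyset\ne J\subset I}(\mathbb L-1)^{|J|-1}[\widetilde E_J^\circ]\prod_{j\in J}\frac{\mathbb L^{-\nu_j}T^{N_j}}{1-\mathbb L^{-\nu_j}T^{N_j}}\in\mathcal M[[T]].\tag{1}
$$
Here $\widetilde E_J^\circ$ is the standard étale cover, of degree $N_J=\gcd_{j\in J}N_j$, of the stratum $E_J^\circ$ [BN]. We call $\nu_i/N_i$ the *slope* of $E_i$, and define slopes in the same way on any normal model.

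The series has a *pole of order at most $m$* at $q\in\mathbb Q$ if it is an $\mathcal M[T]$-linear combination of products $\prod(1-\mathbb L^aT^b)^{-1}$, each with at most $m$ factors satisfying $a/b=q$. The least such $m$ is $\operatorname{ord}(q)$, and $q$ is a *pole* if $\operatorname{ord}(q)>0$.

Following Halle and Nicaise, $X$ has the *monodromy property* if $Z_{X,\omega}$ can be written using only denominators $1-\mathbb L^aT^b$ for which $e^{2\pi ia/b}$ is a monodromy eigenvalue on $H^*(X_{\bar K},\mathbb Q_\ell)$.

### Previous results

Let $r_0$ be the smallest slope, and let $\delta+1$ be the largest number of components of slope $r_0$ with a common point. Halle and Nicaise proved that $-r_0$ is the largest pole, that it has order $\delta+1$, and that it gives a monodromy eigenvalue [HN, Theorems 3.2.3 and 3.3.3]. The monodromy property was known for the following classes of K3 surfaces.

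- Surfaces with semistable reduction (Stewart–Vologodsky [SV]).
- Surfaces with an equivariant Kulikov model (Halle–Nicaise [HN]). These include Kummer surfaces (Overkamp [Ov]).
- Surfaces with a triple-point-free model. Jaspers [Ja] determined the poles and proved the property for flowerpot degenerations and some chain degenerations. Lunardon [Lu] settled the remaining chains, and also constructed further examples with several poles.

Jaspers asked whether all K3 surfaces have the property [Ja, §6.5]. The question is also recorded as open in [Pa].

### New results

Let $P_X$ be the characteristic polynomial of a topological generator $\sigma$ of $\mathrm{Gal}(\bar K/K)$ on $H^2(X_{\bar K},\mathbb Q_\ell)$. For $q\in\mathbb Q$, let $\Phi_q$ be the minimal polynomial of $e^{2\pi iq}$ over $\mathbb Q$.

**Theorem A.** *Every K3 surface over $K$ has the monodromy property. More precisely, let $\mathcal P$ be the set of poles of $Z_{X,\omega}$.*

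1. *The series $Z_{X,\omega}$ lies in $\mathcal M[T,(1-\mathbb L^aT^b)^{-1}]_{a/b\in\mathcal P}$, and every pole other than $-r_0$ is simple.*
2. *The polynomial $\prod_{q\in\mathcal P}\Phi_q^{\operatorname{ord}(q)}$ divides $P_X$.*

Part 2 is stronger than the monodromy property. Poles that are congruent modulo $\mathbb Z$ account for separate copies of the same eigenvalue.

We also determine the poles. On any snc model, put
$$
Z^\chi(s)=\sum_{\emptyset\neq J\subset I}N_J\,\chi(E_J^\circ)\prod_{j\in J}\frac1{\nu_j+N_js},\qquad m(r)=-\operatorname{Res}_{s=-r}Z^\chi(s).
$$

**Theorem B.** *For every rational $r\ne r_0$, the number $m(r)$ is a non-negative integer, and $-r$ is a pole of $Z_{X,\omega}$ if and only if $m(r)>0$.*

This extends Jaspers' determination of the poles to all K3 surfaces (see the remark at the end of §6).

### Method

On a minimal dlt model, poles other than $-r_0$ can arise only from finitely many points, which become rational double points (RDPs) of the special fibre after base change. We remove these points by equivariant weighted blow-ups. Each blow-up produces an affine surface with a non-exact volume form, and the class of that form is the required monodromy eigenvector.

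The use of auxiliary horizontal divisors in §2 follows [HN, §5], which builds on ideas of Gabber. Non-equivariant versions of our blow-ups appear in work on bubbling of Kähler–Einstein metrics [dBS, Od, Ta]. Lemma 2(c) also follows from the classical period map for simple singularities [Lo]; we give a direct proof.

**Conventions.** For a surface $Y$ with RDPs, $\widetilde Y$ is its minimal resolution. For geometric and cohomological statements about varieties and algebraic families, we use the Lefschetz principle to assume $k=\mathbb C$ when convenient.

## 2. Local zeta functions

A *model* is a separated flat $R$-scheme $\mathcal X$ of finite type whose generic fibre is a smooth surface with a volume form $\omega$. Bultot and Nicaise [BN] define its zeta function, with coefficients in the Grothendieck ring over $\mathcal X_k$, using equivariant Néron smoothenings. Restriction to a constructible set $W\subset\mathcal X_k$ gives a series $Z(\mathcal X;W)\in\mathcal M[[T]]$. The following properties are immediate from that definition.

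- The series is additive in $W$ and depends only on a neighbourhood of $W$.
- If $\varphi:\mathcal X'\to\mathcal X$ is proper and an isomorphism on generic fibres, then $Z(\mathcal X';\varphi^{-1}W)=Z(\mathcal X;W)$.
- If $\mathcal X$ is a proper model of $X$, then $Z(\mathcal X;\mathcal X_k)=Z_{X,\omega}$.

We use their formula [BN, Proposition 3.6.1 and Theorem 5.3.1]. Suppose $\mathcal X$ has a regular Zariski log structure over the standard log structure of $\operatorname{Spec}R$. Horizontal boundary components are allowed. Let $W\subset\mathcal X_k$ be locally closed in a log stratum whose characteristic monoid $Q$ has rank $l$. Then
$$
Z(\mathcal X;W)=[\widetilde W](\mathbb L-1)^{l-1}\sum_v\mathbb L^{-v(\omega)}T^{v(t)}.\tag{2}
$$
The sum runs over homomorphisms $v:Q\to\mathbb N$ that are positive on $Q\setminus\{0\}$, and $\omega$ is viewed as a section of the log canonical bundle. If $e$ is the largest integer dividing $t$ in $Q$, then $\widetilde W\to W$ is the torsor of $e$-th roots of the unit $t/\phi^e$, for a suitable monomial $\phi$. The sum is evaluated as a rational function, and denominators $1-\mathbb L^{-1}$ are cancelled against factors $\mathbb L-1$.

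A *presentation* of an open subscheme of $\mathcal X$ consists of the following data.

- An $R$-scheme $\mathcal U$ of finite type, an action of a diagonalizable group $H$ on $\mathcal U$ with finite stabilizers, and an affine quotient map $p:\mathcal U\to\mathcal U/H$ onto that open subscheme.
- Eigenfunctions $z_1,\dots,z_j$ on $\mathcal U$ with $t=\varepsilon z_1^{n_1}\cdots z_j^{n_j}$, where $\varepsilon$ is a unit and $n_i>0$.

We require that $D=\{z_1=\dots=z_j=0\}$ be smooth over $k$, and that the $z_i$ form a regular sequence along $D$. We also require that the components of $p(\{z_i=0\})$ meeting $p(D)$ have a common slope $r_i$.

**Proposition 1.** *Let $W\subset p(D)$ be locally closed.*

*(a) There is $A\in T\mathcal M[T]$ of degree at most $\sum n_i$ with*
$$
Z(\mathcal X;W)=\frac{(\mathbb L-1)^{j-1}A(T)}{\prod_{i=1}^j(1-\mathbb L^{-r_in_i}T^{n_i})}.
$$

*(b) If $\varepsilon=1$, this series depends only on the $n_i$, the $r_i$, the characters of the $z_i$, and the formal completion of $D$ along $p^{-1}(W)$ with its $H$-action.*

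*(c) If $H=\mu_n$, $j=1$, $t=z_1^n$, and the character of $z_1$ is faithful, then $\chi(A(1))=n\chi(W)$.*

*Proof.* By Noetherian induction it suffices to treat a dense open subset of $\overline{\{\xi\}}$, for each point $\xi\in W$.

Let $\operatorname{Spec}B$ be the pullback of $\mathcal U$ to $\operatorname{Spec}\mathcal O_{\mathcal X,\xi}$. The ring $B$ is graded by the character group $\Lambda$ of $H$, and $B_0=\mathcal O_{\mathcal X,\xi}$. The homogeneous non-units generate a proper ideal $\mathfrak m$. The degrees of the homogeneous units form a subgroup $\Lambda'$, which has finite index because stabilizers are finite.

The quotient $B/\mathfrak m$ is a twisted group algebra of $\Lambda'$ over $\kappa(\xi)$. It is therefore regular, and its graded modules are free. The ring $B$ is regular along $V(\mathfrak m)\subset D$. Extend $z_1,\dots,z_j$ to homogeneous elements $z_1,\dots,z_l$ giving a basis of $\mathfrak m/\mathfrak m^2$. Then
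$$
\operatorname{gr}_{\mathfrak m}B=(B/\mathfrak m)[z_1,\dots,z_l].
$$

Put $M=\{a\in\mathbb Z^l:\deg z^a\in\Lambda'\}$ and $Q=M\cap\mathbb N^l$. Choose homogeneous units $\gamma_a$, multiplicative in $a\in M$, such that $\gamma_az^a$ has degree $0$.

Every homogeneous element of $\mathfrak m$ has a power equal to a unit times an element of the maximal ideal of $B_0$. So the ideals $(\mathfrak m^d)_0$ define the usual topology on $B_0$. Their associated graded ring is $\kappa(\xi)[Q]$. Hence the monomials $\gamma_az^a$ give an isomorphism $\widehat B_0\cong\kappa(\xi)[[Q]]$.

Thus $a\mapsto\gamma_az^a$ defines a log structure that is regular at $\xi$. It is regular on a neighbourhood, by [Ka, Proposition 7.1] and excellence. Near $\xi$, the stratum through $\xi$ is $\overline{\{\xi\}}$. The function $t$ is a unit times the monomial of exponent $\mathbf n=(n_1,\dots,n_j,0,\dots,0)$.

For $i\le j$, let $v_i\in M^\vee$ be the $i$-th coordinate function. Then $v_i(t)=n_i$ and $v_i(\omega)=r_in_i$. For $i>j$, let $v_i$ be the primitive vector on the ray of the $i$-th coordinate function. This ray corresponds to a horizontal divisor, so $v_i(t)=0$ and $v_i(\omega)=1$. Let $\Pi=M^\vee\cap\sum_i(0,1]v_i$. For a small dense open $W'\subset\overline{\{\xi\}}$, formula (2) gives (a) with
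$$
A(T)=[\widetilde {W'}]\,\mathbb L^{l-j}\sum_{v\in\Pi}\mathbb L^{-v(\omega)}T^{v(t)}.
$$

The lattice $M$ is read off from $B/\mathfrak m$, the graded module $\mathfrak m/(\mathfrak m^2+(z_1,\dots,z_j))$, and the characters of $z_1,\dots,z_j$. The torsor $\widetilde{W'}$ is generically given by a root of $\varepsilon/\gamma_{\mathbf n}\bmod\mathfrak m$. This proves (b).

In (c), the character of $z_1$ generates $\Lambda/\Lambda'$, say of order $d$. All coordinate functions with $i>1$ are then primitive, so $|\Pi|=d$. The cover $\widetilde{W'}\to W'$ has degree $n/d$. Hence $\chi(A(1))=n\chi(W')$. ∎

### Pieces and constant families

Let $R_n=k[[\pi]]$ with $\pi^n=t$. An *equivariant model* is a flat quasi-projective $R_n$-scheme $\mathcal Y$ with a compatible $\mu_n$-action, whose generic fibre is a smooth surface with an invariant volume form $\omega$. For a $\mu_n$-stable set $W\subset\mathcal Y_k$, write
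$$
Z(\mathcal Y;W)=Z(\mathcal Y/\mu_n;W/\mu_n).
$$
We may replace $n$ by a multiple and $\mathcal Y$ by its base change. This changes neither the quotient nor the special fibre.

A *piece of slope $r\in\frac1n\mathbb Z$* is a $\mu_n$-stable open subscheme $Y\subset\mathcal Y_k$ such that $Y$ is normal with at most RDPs and $\pi^{-nr}\omega$ generates $\omega_{\mathcal Y/R_n}$ along $Y$. It may be disconnected. Let $\eta_Y$ be the restriction of $\pi^{-nr}\omega$ to $Y$. The components of $Y/\mu_n$ have slope $r$, because log differentials commute with tame base change.

The constant family $\widetilde Y\times\operatorname{Spec}R_n$, with the diagonal action and the form $\pi^{nr}\eta_Y$, is an equivariant model. Let $Z_r(Y;W)$ be its zeta function on the preimage of $W\subset Y$, and put $Z_r(Y)=Z_r(Y;Y)$. This definition uses only $Y$, its action, $r$ and $\eta_Y$. Proposition 1 with $z_1=\pi$ gives
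$$
Z_r(Y)=\frac{A(T)}{1-\mathbb L^{-nr}T^n},\qquad A(0)=0,\quad\deg A\le n,\quad\chi(A(1))=n\chi(\widetilde Y/\mu_n).\tag{3}
$$
By Proposition 1(b), $Z(\mathcal Y;Y_{\rm reg})=Z_r(Y;Y_{\rm reg})$. Therefore
$$
Z(\mathcal Y;Y)=Z_r(Y)+\sum_O\Delta(\mathcal Y,O),\qquad \Delta(\mathcal Y,O):=Z(\mathcal Y;O)-Z_r(Y;O),\tag{4}
$$
where $O$ runs over the $\mu_n$-orbits of singular points of $Y$.

## 3. Affine deformations of Kleinian singularities

Let $\Gamma\subset\mathrm{SL}_2$ be finite and nontrivial. Write $C=\mathbb A^2/\Gamma=\{f(x_1,x_2,x_3)=0\}$, with the grading induced from $\mathbb A^2$. If $\deg x_i=w_i$ and $\deg f=h$, then $w_1+w_2+w_3=h+2$.

Let $g_1,\dots,g_\tau$ be a monomial basis of $k[x]/(\partial f)$. Thus $\tau$ is the Tjurina number of $C$. The socle of this algebra has degree $h-4$, so $d_i=h-\deg g_i>0$. For $c\in k^\tau$, put
$$
F_c(x,u)=f(x)+\sum_ic_iu^{d_i}g_i(x),\qquad\mathcal V=\{F_c=0\}\subset\mathbb A^4.
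$$
Setting $\deg u=1$ gives a $\mathbb G_m$-action on $\mathcal V$. The fibre of $u:\mathcal V\to\mathbb A^1$ over $0$ is $C$. Let $V$ be the fibre over $1$, so that $\mathcal V\setminus C\cong V\times\mathbb G_m$. The relative form $\eta=\operatorname{Res}(dx_1dx_2dx_3/F_c)$ has degree $2$. The images of the graded parts of $k[\mathcal V]$ filter $k[V]$, with associated graded ring $k[C]$.

**Lemma 2.** *Suppose $c\ne0$.*

*(a) The surface $V$ has at most RDPs, each of Tjurina number less than $\tau$.*

*(b) For $U=V_{\rm reg}$ and for $U=\widetilde V$, the map $H^2_c(U)\to H^2(U)$ is an isomorphism with rational coefficients.*

*(c) The class of $\eta$ in $H^2_{\rm dR}(V_{\rm reg})$ is nonzero.*

*Proof.* (a) Put $F=F_c(x,1)$. The leading forms of the $\partial_iF$ are the regular sequence $\partial_if$. So the $g_i$ are also a basis of $k[x]/(\partial F)$. Euler's identity gives
$$
hF-\sum_iw_ix_i\partial_iF=\sum_id_ic_ig_i.
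$$
The right side is nonzero in this algebra, so $\dim k[x]/(F,\partial F)<\tau$. The singular points of the fibres of $u$ tend to the origin as $u\to0$. They are RDPs because small deformations of RDPs have only RDPs.

(b) Choose a function $\|x\|$ on $\mathbb C^3$ that is smooth and positive away from $0$ and homogeneous of degree $1$. The cone $C$ meets $\{\|x\|=1\}$ transversally in $S^3/\Gamma$, and so do the fibres of $u$ for small $u$. After rescaling, the end of $V$ is therefore diffeomorphic to $(S^3/\Gamma)\times\mathbb R$. Hence $U$ is the interior of a compact manifold whose boundary components are rational homology $3$-spheres. The exact sequence of this pair gives (b).

(c) Suppose the class vanishes on $V_{\rm reg}$. Then the class of $\eta$ on $\widetilde V$ is a combination of exceptional curves. It is orthogonal to all these curves, so it is zero by negative definiteness.

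Since $V$ is affine with rational singularities, $H^1(\widetilde V,\mathcal O)=0$. The Hodge–de Rham spectral sequence then shows that $\eta=d\beta$ for a global algebraic $1$-form $\beta$. Define a vector field $\xi$ by $\iota_\xi\eta=2\beta$. By normality it is a derivation of $k[V]$. Its divergence with respect to $\eta$ is $2$. The Euler field $\theta_{\rm Eu}$ of $C$ also has divergence $2$.

We claim that every divergence-free derivation $\vartheta$ of $k[C]$, homogeneous of degree $e\ge0$, lifts to a divergence-free $k[u]$-derivation of $k[\mathcal V]$ of degree $e$. Indeed, $\iota_\vartheta\eta$ is closed of degree $e+2$. By Cartan's formula it equals $d\phi$, where
$$
\phi=(e+2)^{-1}\iota_{\theta_{\rm Eu}}\iota_\vartheta\eta\in k[C].
$$
Lift $\phi$ to a homogeneous element of $k[\mathcal V]$ and take its fibrewise Hamiltonian field. This proves the claim.

Extend $\xi$ to $V\times\mathbb G_m$. For some $e\ge0$, the field $\theta=u^e\xi$ is a $k[u]$-derivation of $k[\mathcal V]$, of degree $e$ and divergence $2u^e$. If $e>0$, then $\theta|_C$ is divergence-free. Subtract a lift given by the claim and divide by $u$. The result has degree $e-1$ and divergence $2u^{e-1}$.

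We thus reach $e=0$. Applying the claim to $\theta|_C-\theta_{\rm Eu}$, we may also assume $\theta|_C=\theta_{\rm Eu}$. Now $\theta$ preserves the filtration of $k[V]$ and acts as the scalar $a$ on its $a$-th graded piece. It is therefore diagonalizable, and its eigenspaces give an algebra isomorphism $k[V]\cong k[C]$. This contradicts (a). ∎

**Lemma 3.** *Suppose $c\neq0$. Let a finite group $G$ act on $\mathcal V$, diagonally on the $x_i$ and trivially on $u$. Then*
$$
m:=\chi(\widetilde C/G)-\chi(\widetilde V/G)\ge0.
$$
*If $m=0$, there is a projective $G\times\mathbb G_m$-equivariant morphism $\widetilde{\mathcal V}\to\mathcal V$, with $\widetilde{\mathcal V}$ smooth over $\mathbb A^1$, that induces the minimal resolution on every fibre.*

*Proof.* We first show that divisor classes span $H^2(\widetilde V,\mathbb Q)$. A holomorphic $2$-form on a smooth compactification $\overline V$ of $\widetilde V$ is square integrable, and it equals $\phi\eta$ for some $\phi\in k[V]$. If $\phi\ne0$ has filtration degree $a$, rescaling shows that the integral of $|\phi\eta|^2$ over $\{\lambda\le\|x\|\le2\lambda\}$ grows like $\lambda^{2a+4}$. Hence $p_g(\overline V)=0$, and divisors span $H^2(\overline V,\mathbb Q)$. By Lemma 2(b), this group surjects onto $H^2(\widetilde V,\mathbb Q)$.

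By inversion of adjunction [KM, Theorem 5.50], the pair $(\mathcal V,C)$ is plt. In particular the Gorenstein threefold $\mathcal V$ is canonical. Take a projective $G\times\mathbb G_m$-equivariant resolution and run the $G$-equivariant minimal model program over $\mathcal V$ [Pr]. Each step is also $\mathbb G_m$-equivariant, since $\mathbb G_m$ is connected. We obtain a projective crepant morphism $\varphi:\widetilde{\mathcal V}\to\mathcal V$ such that $\widetilde{\mathcal V}$ is terminal and its $G$-invariant Weil divisors are $\mathbb Q$-Cartier.

Over $u\ne0$, equivariance and terminality give $\widetilde{\mathcal V}=\widetilde V\times\mathbb G_m$. The pair $(\widetilde{\mathcal V},\varphi^*C)$ is crepant to the plt pair $(\mathcal V,C)$. So the Cartier divisor $C'=\varphi^*C$ contains no exceptional divisor, and it is normal [KM, Proposition 5.51]. By adjunction $C'\to C$ is crepant. Thus $C'$ is obtained from $\widetilde C$ by contracting some exceptional curves.

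Let $e'\le e$ be the numbers of $G$-orbits of exceptional curves on $C'$ and on $\widetilde C$. The group $\mathbb G_m$ contracts $\mathcal V$ to the origin, and $\varphi$ is proper and equivariant. Hence $H^2(\widetilde{\mathcal V},\mathbb Q)=H^2(\varphi^{-1}(0),\mathbb Q)$, and its $G$-invariant part has dimension $e'$.

Every class in $H^2(\widetilde V,\mathbb Q)^G$ is represented by an invariant $\mathbb Q$-divisor. The closure of its $\mathbb G_m$-orbit is $G$-invariant, hence $\mathbb Q$-Cartier, so the class extends to an invariant class on $\widetilde{\mathcal V}$. Therefore
$$
\chi(\widetilde V/G)\le1+\dim H^2(\widetilde V,\mathbb Q)^G\le1+e'\le1+e=\chi(\widetilde C/G).
$$
If $m=0$, then $e'=e$, so $C'=\widetilde C$. The flat morphism $\widetilde{\mathcal V}\to\mathbb A^1$ then has smooth fibres. ∎

## 4. Blowing up a rational double point

**Proposition 4.** *Let $Y$ be a piece of slope $r$ in an equivariant model $\mathcal Y$. Let $O$ be an orbit of singular points of $Y$, of type $C$. After replacing $n$ by a multiple, there is an equivariant projective morphism $\mathcal Y'\to\mathcal Y$, an isomorphism away from $O$, with the following properties.*

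*(a) Over $O$ there is a piece $\mathbf V=\mu_n\times^GV$ of slope $r'>r$. Here $G$ is the stabilizer of a point of $O$, and $V$ with its $G$-action is as in Lemma 3, with $c\ne0$. On $V$, the form $\eta_{\mathbf V}$ is a nonzero constant multiple of $\eta$.*

*(b) Put $\mathbf C=\mu_n\times^GC$, using the action on $C\subset\mathcal V$. Then*
$$
\Delta(\mathcal Y,O)=Z_{r'}(\mathbf V)-Z_{r'}(\mathbf C)+\sum_{O'}\Delta(\mathcal Y',O'),
$$
*where $O'$ runs over the orbits of singular points of $\mathbf V$.*

*(c) If the integer $m$ of Lemma 3 is zero, then $Z_{r'}(\mathbf V)=Z_{r'}(\mathbf C)$.*

*Proof.* **Step 1: a normal form.** Fix $o\in O$ with stabilizer $G$. The action of $G$ on $\widehat{\mathcal O}_{Y,o}=k[[y_1,y_2]]^\Gamma$ lifts to an action of a finite extension of $G$ by $\Gamma$ on $k[[y_1,y_2]]$. This holds because the punctured spectrum of $k[[y_1,y_2]]$ is the universal cover of that of $\widehat{\mathcal O}_{Y,o}$. Linearize the lifted action. Since $G$ is cyclic, we obtain $\widehat{\mathcal O}_{Y,o}=k[[x]]/(f)$ as in §3, where the $x_i$ and $f$ are $G$-eigenvectors.

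Lift the $x_i$ to eigenvectors. By flatness, $\widehat{\mathcal O}_{\mathcal Y,o}=k[[x,\pi]]/(F)$ for an eigenvector $F\equiv f\bmod\pi$. We can arrange that
$$
F=f+\sum_ia_i(\pi)g_i,\qquad a_i(0)=0.
$$
Indeed, suppose this holds modulo $\pi^d$, with next term $\pi^d\phi(x)$. Write $\phi=\sum b_ig_i+\sum\psi_l\partial_lf$ with $b_i\in k$. Taking isotypic components, we may assume that $\pi^d\psi_l$ has the character of $x_l$. The equivariant substitution $x_l\mapsto x_l-\pi^d\psi_l$ gives the required form modulo $\pi^{d+1}$. These substitutions converge.

The generic fibre is smooth, so $\widehat{\mathcal O}_{\mathcal Y,o}[1/\pi]$ is regular and some $a_i$ is nonzero. After enlarging $n$, the number
$$
\rho=\min_i\operatorname{ord}_\pi(a_i)/d_i
$$
is a positive integer. Let $c_i$ be the coefficient of $\pi^{\rho d_i}$ in $a_i$. Then $c\ne0$. Give $x_i$ weight $\rho w_i$ and $\pi$ weight $1$. The initial form of $F$ is $F_c(x,\pi^\rho)$.

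We can write $\omega=\kappa\,\pi^{nr}\operatorname{Res}(dx/F)$ with $\kappa$ a unit. Since $\omega$ is invariant, $\kappa$ is an eigenvector. Since $\kappa(o)\ne0$, it is invariant.

**Step 2: the blow-up.** Let $I_a\subset\mathcal O_{\mathcal Y}$ be the $\mu_n$-stable ideal, cosupported on $O$, that at $o$ consists of the elements of weight at least $a$. Put $I_a=\mathcal O_{\mathcal Y}$ for $a\le0$. Define
$$
\mathcal Y'=\operatorname{Proj}\bigoplus_{a\ge0}I_a,\qquad\mathcal R=\bigoplus_{a\in\mathbb Z}I_az_1^{-a},\qquad z_2=\pi z_1^{-1}\in\mathcal R.
$$
Let $\mathcal U\subset\operatorname{Spec}\mathcal R$ be the open set on which some $I_az_1^{-a}$ with $a>0$ does not vanish. Then $\mathcal Y'=\mathcal U/\mathbb G_m$, and the preimage of $O$ is $\{z_1=0\}/\mathbb G_m$. The factor of $\mathcal R/(z_1)$ belonging to $o$ is
$$
k[x,z_2]/\bigl(F_c(x,z_2^\rho)\bigr).\tag{5}
$$

On the chart $z_2\ne0$, use the coordinates $x_i'=x_i/\pi^{\rho w_i}$. By (5), the special fibre of this chart is $\mathbf V=\mu_n\times^GV$, where $V=\{F_c(x',1)=0\}$. The $x_i'$ and $F_c(x',1)$ are eigenvectors. The characters of the $x_i'$ therefore define a $G$-action on $\mathcal V$ that fixes $u$. With $F'=\pi^{-\rho h}F$, we have
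$$
\operatorname{Res}(dx/F)=\pi^{2\rho}\operatorname{Res}(dx'/F').
$$
So $\mathbf V$ is a piece of slope $r'=r+2\rho/n$, and $\eta_{\mathbf V}|_V=\kappa(o)\eta$. This proves (a).

The rest of the preimage of $O$ is $D/\mathbb G_m$, where $D=\{z_1=z_2=0\}\subset\mathcal U$. By (5), $z_1,z_2$ is a regular sequence, and
$$
D=\mu_n\times^G\bigl(\{f=0\}\setminus\{0\}\bigr)
$$
is smooth. Moreover $t=(z_1z_2)^n$. We thus have a presentation of $\mathcal Y'/\mu_n$ with $H=\mathbb G_m\times\mu_n$ and slopes $r',r$. Let $Z_D$ be the contribution of $D/H$. Then
$$
Z(\mathcal Y;O)=Z_D+Z(\mathcal Y';\mathbf V).\tag{6}
$$
By Proposition 1(b), $Z_D$ does not depend on the series $a_i(\pi)$ once $f$, the characters, $r$ and $\rho$ are fixed.

**Step 3: two comparison families.** For $b\in\{0,c\}$, consider
$$
\mathcal N_b=\mu_n\times^G\{F_b(x,\pi^\rho)=0\}\subset\mu_n\times^G\mathbb A^3_{R_n},
$$
with the invariant form induced by $\pi^{nr}\operatorname{Res}(dx/F_b(x,\pi^\rho))$. Put $\mathbf V_c=\mathbf V$ and $\mathbf V_0=\mathbf C$. Blow up the origins of the special fibre with the same weights as in Step 2. The chart $z_2\ne0$ is now exactly $\mathbf V_b\times\operatorname{Spec}R_n$.

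The set $\operatorname{Sing}(\mathbf V_b)\times\operatorname{Spec}R_n$ is finite over $R_n$, so it is closed in the whole blow-up. We may therefore replace the chart by $\widetilde{\mathbf V}_b\times\operatorname{Spec}R_n$ without changing a neighbourhood of $D/\mathbb G_m$. The result is an equivariant model $\mathcal N_b''$, proper over $\mathcal N_b$. Its zeta function over the origins is $Z_D+Z_{r'}(\mathbf V_b)$.

Suppose $\mathcal N_b$ has an equivariant projective simultaneous minimal resolution $\widetilde{\mathcal N}_b$. Its special fibre is a smooth piece of slope $r$. The completion of that piece along the exceptional curves is equivariantly isomorphic to the completion of $\widetilde Y$ over $O$. By Proposition 1(b), the zeta function of $\widetilde{\mathcal N}_b$ over the origins is $Z_r(Y;O)$.

The models $\widetilde{\mathcal N}_b$ and $\mathcal N_b''$ are proper over $\mathcal N_b$ and have the same generic fibre. The closure of that generic fibre in their fibre product is proper over both. Hence, whenever $\widetilde{\mathcal N}_b$ exists,
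$$
Z_r(Y;O)=Z_D+Z_{r'}(\mathbf V_b).\tag{7}
$$

The family $\mathcal N_0$ is constant, so (7) holds for $b=0$. Subtracting it from (6), and applying (4) to $\mathbf V$, proves (b).

If $m=0$, pull back the resolution of Lemma 3 along $u=\pi^\rho$. The $G$-action on $(x,\pi^\rho)$ differs from the $G$-action on $\mathcal V$ by a homomorphism $G\to\mathbb G_m$. So the pullback is $G$-equivariant and yields $\widetilde{\mathcal N}_c$. Thus (7) also holds for $b=c$, which proves (c). ∎

## 5. The minimal model

**Reduction to an algebraic family.** The polynomial $P_X$ is determined by A'Campo's formula [Ni, Theorem 2.6.2]:
$$
(T-1)^2P_X(T)=\prod_i(T^{N_i}-1)^{\chi(E_i^\circ)}.
$$
So Theorems A and B involve only the special fibre of an snc model, the covers $\widetilde E_J^\circ$, and the numbers $N_i,\nu_i$.

We use the standard approximation argument (compare [NX, §4.2]). Take a projective snc model. Multiplying $\omega$ by a power of $t$ shifts all slopes by the same integer, so we may assume that $\omega$ is a regular section of the relative dualizing sheaf. Spread out the model and the section over a finitely generated $k[t]$-subalgebra $A\subset R$. We may assume that the family is flat, projective and Gorenstein, and that over $A[1/t]$ it is a family of K3 surfaces with a volume form.

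By Artin approximation, for any $d$ there is a $k[t]$-homomorphism from $A$ to the henselization of $k[t]_{(t)}$ that agrees with the inclusion modulo $t^d$. Pull back the family along it. For $d\ge2$ we get an snc model with the same special fibre and the same covers. For large $d$ the $\nu_i$ are also the same.

We may therefore assume that $(X,\omega)$ comes from a family over a smooth pointed $k$-curve with local parameter $t$.

Shrink the curve and run the relative minimal model program for the snc model with its reduced special fibre as boundary [NX, §2.2]. We obtain a projective $\mathbb Q$-factorial model $\mathcal X$ of $X$ such that $(\mathcal X,\mathcal X_{k,\rm red})$ is dlt and $K_{\mathcal X}+\mathcal X_{k,\rm red}$ is relatively nef. We use the same notation over the curve and over $R$.

The divisor $\sum\nu_iE_i$ on $\mathcal X$ is relatively nef and supported on the connected special fibre, so it is proportional to that fibre. Thus all components have the same slope. This slope is $r_0$, because the pair is log canonical.

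Let $W\subset\mathcal X_k$ be the set of points lying on at least two components. Let $n$ be a common multiple of the multiplicities, and let $\mathcal Y$ be the normalization of $\mathcal X\times_RR_n$. Then $\mathcal Y/\mu_n=\mathcal X$.

**Lemma 5.** *(a) Every point of $W$ lies in $p(D)$ for some presentation in which all $r_i$ equal $r_0$.*

*(b) The preimage $Y_0\subset\mathcal Y_k$ of $\mathcal X_k\setminus W$ is a piece of slope $r_0$.*

*Proof.* We use these standard facts on dlt pairs [KM, 5.20, 5.22, 5.51; Ko, Theorems 4.16 and 4.20].

- The underlying variety is Cohen–Macaulay.
- The lc centres are the components of intersections of boundary components. They are normal, and the pair is snc at their generic points.
- An intersection of lc centres is a union of lc centres.
- A finite crepant cover multiplies log discrepancies by ramification indices.

(a) Let $E_1,\dots,E_j$, with $j\ge2$, be the components through the point. Choose an affine neighbourhood $U$ that meets no other component and on which $bE_i=\operatorname{div}(\phi_i)$ for some $b>0$. Let $\mathcal U$ be the normalization of the cover of $U$ defined by $z_i^b=\phi_i$ for $1\le i\le j$. With $H=\mu_b^j$ we have $\mathcal U/H=U$.

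The cover is étale in codimension one. By purity it is étale over the smooth locus of $U$. Hence $\operatorname{div}(z_i)$ is the reduced preimage of $E_i$, and $(\mathcal U,\sum\operatorname{div}z_i)$ is dlt. Also, $t$ is a unit times $\prod z_i^{N_i}$.

The lc centres of $\mathcal U$ map onto lc centres of $U$, so they have codimension at most $j$. The components of $D=\{z_1=\dots=z_j=0\}$ are lc centres of codimension $j$. They are therefore disjoint and normal. Having dimension at most one, they are smooth.

Since $\mathcal U$ is Cohen–Macaulay, the $z_i$ form a regular sequence and $D$ has no embedded points. As $D$ is generically reduced, it is smooth.

(b) By Abhyankar's lemma and normality, $\mathcal Y_k$ is reduced. The form $\pi^{-nr_0}\omega$ generates the relative canonical sheaf in codimension one, hence everywhere. The pair $(\mathcal Y,\mathcal Y_k)$ is crepant to $(\mathcal X,\mathcal X_{k,\rm red})$, which is plt outside $W$. So $(\mathcal Y,\mathcal Y_k)$ is plt along $Y_0$, and $\mathcal Y$ is Gorenstein there. By adjunction [KM, 5.50 and 5.51], $Y_0$ is normal, klt and Gorenstein. Its singularities are therefore RDPs. ∎

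## 6. Proofs of the theorems

Apply Proposition 4 to each singular orbit of $Y_0$, then to each singular orbit of the new pieces, and so on. By Lemma 2(a), the Tjurina numbers decrease strictly, so the process stops.

We obtain a projective equivariant model $\mathcal Y^*$ over some $R_n$, together with finitely many surfaces $\mathbf V_\alpha$ and $\mathbf C_\alpha$, slopes $r_\alpha>r_0$, and integers $m_\alpha\ge0$. Formula (4) and Proposition 4(b) give
$$
Z_{X,\omega}=Z(\mathcal X;W)+Z_{r_0}(Y_0)+\sum_\alpha\bigl(Z_{r_\alpha}(\mathbf V_\alpha)-Z_{r_\alpha}(\mathbf C_\alpha)\bigr).
$$

Let $Z_0$ be the sum of the first two terms. By Lemma 5 and Proposition 1(a), $Z_0$ is a finite sum of expressions
$$
\frac{(\mathbb L-1)^{j-1}A(T)}{\prod_{i=1}^j(1-\mathbb L^{-r_0n_i}T^{n_i})}.
$$
Group the other terms by slope. By (3),
$$
Z_{X,\omega}=Z_0+\sum_{r>r_0}\frac{A_r(T)}{1-\mathbb L^{-nr}T^n},\qquad\chi(A_r(1))=-n\sum_{r_\alpha=r}m_\alpha,\tag{8}
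$$
where $A_r(0)=0$ and $\deg A_r\le n$.

### Proof of Theorem B and Theorem A(1)

Consider the Poincaré specialization $\mathcal M\to\mathbb Z[y^{\pm1}]$. It forgets the action, sends $\mathbb L$ to $y^2$, and gives $\chi$ at $y=1$. Apply it to (1) and (8), put $T=y^{-2s}$, multiply by $y^2-1$, and let $y\to1$. This gives
$$
Z^\chi(s)=\Bigl(\text{a polynomial in }\frac1{s+r_0}\Bigr)-\sum_\alpha\frac{m_\alpha}{s+r_\alpha}.
$$
Hence $m(r)=\sum_{r_\alpha=r}m_\alpha$ for $r\ne r_0$. This is a non-negative integer.

If $m(r)=0$, then $m_\alpha=0$ whenever $r_\alpha=r$. Proposition 4(c) gives $A_r=0$ in $\mathcal M[T]$, so $-r$ is not a pole.

Conversely, suppose $-r$ is not a pole. In $\mathbb Q(y)[T]$, the polynomial $1-y^{-2nr}T^n$ is coprime to $1-y^{2a}T^b$ whenever $a/b\ne-r$. By (8), it therefore divides the specialization of $A_r$. That specialization has degree at most $n$ and no constant term, so it is zero. Thus $\chi(A_r(1))=0$, and $m(r)=0$.

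This proves Theorem B. The sum in (8) now involves only slopes $r$ for which $-r$ is a pole, and each term has a single factor in its denominator. This proves Theorem A(1). ∎

### Proof of Theorem A(2)

Let $\Omega$ be the disjoint union of the surfaces $\mathbf V_{\alpha,\rm reg}$. Later blow-ups do not touch these surfaces. So $\Omega$ is open in $\mathcal Y^*_k$, and $\mathcal Y^*$ is smooth over $R_n$ along it.

If $\delta=0$, we add $Y_{0,\rm reg}$ to $\Omega$. In this case $\mathcal X_k$ is irreducible. Otherwise two components of slope $r_0$ would meet at an snc point, and a log resolution that is an isomorphism near that point would give $\delta\ge1$. So $Y_0=\mathcal Y_k$ is a projective surface with RDPs.

The nearby cycles complex $R\Psi\mathbb Q_\ell$ of $\mathcal Y^*$ restricts to $\mathbb Q_\ell$ on $\Omega$. We obtain $\mathrm{Gal}(\bar K/K)$-equivariant maps
$$
H^2_c(\Omega,\mathbb Q_\ell)\longrightarrow H^2(\mathcal Y^*_k,R\Psi\mathbb Q_\ell)=H^2(X_{\bar K},\mathbb Q_\ell)\longrightarrow H^2(\Omega,\mathbb Q_\ell),
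$$
where the Galois group acts on $\Omega$ through $\mu_n$. The composite is the natural map. It is an isomorphism by Lemma 2(b). The same holds on $Y_{0,\rm reg}$ when $\delta=0$, since its ends are links of RDPs. Thus $H^2(\Omega,\mathbb Q_\ell)$ is a Galois-equivariant direct summand of $H^2(X_{\bar K},\mathbb Q_\ell)$.

Since $\omega$ is invariant, $\mu_n$ acts on $\eta_{\mathbf V_\alpha}$ through the character of $\pi^{-nr_\alpha}$. By Lemma 2(c), this form has a nonzero class on $\mathbf V_{\alpha,\rm reg}$. So a generator of $\mu_n$ has an eigenvalue on $H^2(\mathbf V_{\alpha,\rm reg})$ of the same order as $e^{2\pi ir_\alpha}$. The representation is defined over $\mathbb Q$, so its characteristic polynomial is divisible by $\Phi_{-r_\alpha}$. Consequently $\prod_\alpha\Phi_{-r_\alpha}$ divides the characteristic polynomial of $\sigma$ on $H^2(\Omega)$.

It remains to find an additional factor $\Phi_{-r_0}^{\delta+1}$.

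*Case $\delta=0$.* The nonzero holomorphic form $\eta_{Y_0}$ is not exact on the projective surface $\widetilde Y_0$. Its class is orthogonal to the exceptional curves, so it remains nonzero on $Y_{0,\rm reg}$. By the argument just given, the summand $H^2(Y_{0,\rm reg})$ supplies a further factor $\Phi_{-r_0}$.

*Case $\delta\ge1$.* We use [EFM, Theorem A]. It says that the semisimple part of the monodromy acts on the line $F^2H^2_{\lim}$ by $e^{\pm2\pi ir_0}$, and that this line has weight $2+\delta$. Let $N$ be the logarithm of the unipotent part of the monodromy. The map
$$
N^\delta:\operatorname{Gr}^W_{2+\delta}\to\operatorname{Gr}^W_{2-\delta}
$$
is an isomorphism. So the monodromy has a Jordan block of size at least $\delta+1\ge2$ for this eigenvalue. By rationality, the same holds for every root of $\Phi_{-r_0}$. As $\sigma$ has finite order on $H^2(\Omega)$, these blocks occur in a complementary summand.

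In both cases,
$$
\Phi_{-r_0}^{\delta+1}\prod_\alpha\Phi_{-r_\alpha}\quad\text{divides}\quad P_X.
$$
The pole $-r_0$ has order $\delta+1$. Every other pole is simple and equals some $-r_\alpha$. This proves Theorem A(2). Together with Theorem A(1), it gives the monodromy property. ∎

**Remark.** For a Crauder–Morrison model, the components of slope $r\ne r_0$ lie in flowers and are pairwise disjoint. Each such component $E_i$ contributes
$$
-\chi(E_i^\circ)-\sum_{j\ne i,\ E_i\cap E_j\neq\emptyset}\frac{\gcd(N_i,N_j)}{N_i}\cdot\frac{\chi(E_i\cap E_j)}{\nu_j-rN_j}
$$
to $m(r)$. By the tables and numerical relations of [Ja, §3.3], this number is $1$ for the top of a conic-flower and $0$ for every other component. So $m(r)$ counts the conic-flowers whose top has slope $r$, and Theorem B specializes to Jaspers' description of the poles.
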